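# A short proof of the quenched invariance principle for random walks with a bounded cycle representation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the quenched invariance principle of Deuschel and Kösters (*Ann. Inst. H. Poincaré Probab. Statist.* **44** (2008) 574–591) for random walks in random environments built from weighted cycles of bounded length. It uses no heat kernel bound, no Nash or Sobolev inequality and no elliptic regularity. The same proof covers ergodic random conductances which are integrable together with their reciprocals, in any dimension.

## 1. Introduction and summary

We work with the following random walk in random environment (RWRE) on $\mathbb{Z}^d$, $d\ge1$, taken from Deuschel and Kösters [8].

By a *cycle* of length $n\ge1$ we mean a sequence $C=(z_0,\dots,z_n)$ in $\mathbb{Z}^d$ whose only repetition is $z_n=z_0$. We write $x\in C$ for its points and $(x,y)\in C$ for its directed edges $(z_{k-1},z_k)$. These need not join nearest neighbors.

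Fix cycles $C_1,\dots,C_K$ of length at most $\ell$. Let $(T_x)_{x\in\mathbb{Z}^d}$ be a measurable action of $\mathbb{Z}^d$ on a probability space $(\Omega,\mathcal F,\mathbb{P})$, with expectation $\mathbb{E}$. Given random variables $W_1,\dots,W_K\ge0$, put

$$M(\omega):=\sum_{i=1}^K\sum_{x\in\mathbb{Z}^d}W_i(T_x\omega)\mathbf 1_{\{0\in C_i+x\}},\qquad p_z(\omega):=\frac1{M(\omega)}\sum_{i=1}^K\sum_{x\in\mathbb{Z}^d}W_i(T_x\omega)\mathbf 1_{\{(0,z)\in C_i+x\}},$$

where $M>0$ is assumed. Under $P_{x,\omega}$, the Markov chain $(X_n)_{n\ge0}$ starts at $x$ and jumps from $y$ to $y+z$ with probability $p_z(T_y\omega)$. Its steps lie in a finite set not depending on $\omega$. Throughout, $|\cdot|$ is the maximum norm and $e_1,\dots,e_d$ is the standard basis.

*Assumptions.*

(a) *$\mathbb{P}$ is invariant and ergodic under the action $(T_x)_{x\in\mathbb{Z}^d}$.*

(b) *There are constants $0<c\le c'<\infty$ with $c\le M\le c'$.*

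(c) *There are $\varepsilon_0>0$ and $N\in\mathbb{N}$ such that $\max_{n\le N}P_{x,\omega}(X_n=x+e)\ge\varepsilon_0$ for all $x$, all $\omega$ and all $e\in\{\pm e_1,\dots,\pm e_d\}$.*

*Remark.* In [8], ergodicity is required under each of the $d$ coordinate shifts separately. This implies (a).

Let $\beta_n$ be the polygonal interpolation of $k/n\mapsto X_k/\sqrt n$. We regard it as a random element of $\mathscr C([0,\infty[;\mathbb{R}^d)$ with the topology of locally uniform convergence. Our aim is a simple proof of the main theorem of [8]:

**Theorem 1.1.** *Assume* (a)–(c). *For $\mathbb{P}$-a.e. $\omega$, the law of $\beta_n$ under $P_{0,\omega}$ converges weakly to that of a centered $d$-dimensional Brownian motion. Its covariance matrix $A$ is given by* (5.1) *below and is non-degenerate.*

For uniformly elliptic conductances this is due to Sidoravicius and Sznitman [19]. The standard approach, going back to Kozlov [15], is to construct a *corrector function* $\chi=(\chi_1,\dots,\chi_d)$ for which $X_n+\chi(X_n,\omega)$ is a martingale. The difficulty lies in showing that $\chi(X_n,\omega)$ is negligible.

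For this purpose, Deuschel and Kösters prove an isoperimetric and a Nash inequality, derive a Gaussian bound on the transition kernel, and then appeal to the argument of [19]. Later work treats wider classes of nearest-neighbor walks, again with analytic input. Tóth [20] extends Nash's moment bound and obtains quenched convergence of the finite-dimensional distributions. Deuschel, Slowik and Weng [9] obtain the quenched invariance principle from Sobolev inequalities and De Giorgi iteration, following the strategy of [3]. The recent proof in [21] avoids Nash's inequality, but gives convergence in probability with respect to the environment.

We keep the corrector and replace the analytic input by two elementary facts. Let $Z:=\mathbb{E}M$ and $d\mathbb{Q}:=Z^{-1}M\,d\mathbb{P}$. Say that a measurable function $f:\Omega\to\mathbb{R}$ has *finite energy* if

$$\int\sum_zp_z\,(f\circ T_z-f)^2\,d\mathbb{Q}<\infty .$$

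No integrability of $f$ itself is required. The first fact is that the corrector is a gradient, up to an error with arbitrarily small Lipschitz constant.

**Proposition 1.2.** *For each $j$ and each $\varepsilon>0$ there is a function $f$ of finite energy such that, for $\mathbb{P}$-a.e. $\omega$,*

$$|\chi_j(x,\omega)+f(T_x\omega)-f(\omega)|\le\varepsilon|x|\qquad\text{for all }x\in\mathbb{Z}^d .$$

The second fact is that such gradients are negligible along the walk.

**Proposition 1.3.** *If $f$ has finite energy, then for $\mathbb{P}$-a.e. $\omega$,*

$$\frac1{\sqrt n}\max_{k\le n}|f(T_{X_k}\omega)|\longrightarrow0\qquad P_{0,\omega}\text{-a.s.}$$

Together they give $|\chi(X_n,\omega)|\le\varepsilon|X_n|+o(\sqrt n)$. The walk therefore inherits the invariance principle from the martingale, and no separate proof of tightness is needed. Beyond basic probability, we quote only the Lax–Milgram lemma, the pointwise ergodic theorem and the martingale invariance principle.

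Assumptions (b) and (c) serve only to ensure $Z<\infty$ and to prove Lemma 2.1. As a result, the proof also yields:

**Corollary 1.4.** *Consider the random conductance model, $K=d$ and $C_i=(0,e_i,0)$. Assume* (a), *and suppose that $W_i>0$, $\mathbb{E}W_i<\infty$ and $\mathbb{E}W_i^{-1}<\infty$ for all $i$. Then the conclusion of Theorem 1.1 holds.*

For $d\le2$ this is known, see Biskup [7]. For $d\ge3$, the best result we know of is that of Bella and Schäffner [6], who assume $W_i\in L^p$ and $W_i^{-1}\in L^q$ with $1/p+1/q<2/(d-1)$. Moments of order less than one do not suffice [5].

The individual devices used below have precedents.

- Section 2 is the usual Hilbert space construction of the corrector (see [7, 9]), with the sector estimate for cycles from [8, 14].
- Sublinearity on average (Lemma 3.1) is well known, see e.g. [3, 7]. We pass from it to Proposition 1.2 by adapting the Lipschitz truncation of Sobolev functions [1, 11], using McShane's extension formula [18]. For a single transformation, statements of this type go back to Kochergin [13].
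- Lemma 4.1 rests on the comparison of capacities under a sector condition (cf. Lemma 2.6 in [10]). The dyadic truncation that follows it is the one in Maz'ya's capacitary inequality [17]. Functions of finite energy along transient reversible chains were studied in [2].
- Controlling the corrector only along the trajectory is also the strategy of Ba and Mathieu [4] for periodic diffusions. They use a weighted Sobolev inequality and a time change.

What appears to be new is the combination of Propositions 1.2 and 1.3. None of the results in this list is assumed.

Section 2 constructs the corrector. Sections 3 and 4 prove Propositions 1.2 and 1.3, and Section 5 deduces Theorem 1.1 and Corollary 1.4. Appendix A checks that our corrector, and hence the matrix $A$, is the one in [8].

## 2. The energy form and the corrector function

A *cocycle* is a measurable function $F:\mathbb{Z}^d\times\Omega\to\mathbb{R}$ such that, for $\mathbb{P}$-a.e. $\omega$,

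$$F(x+y,\omega)=F(x,\omega)+F(y,T_x\omega)\qquad\text{for all }x,y\in\mathbb{Z}^d .$$

We identify cocycles that agree almost surely, and often omit $\omega$. Examples are the coordinates $\pi_j(x,\omega):=x_j$ and the gradients $\nabla u(x,\omega):=u(T_x\omega)-u(\omega)$. By invariance of $\mathbb{P}$, an almost sure property holds almost surely at all the points $T_x\omega$ at once. We use this without comment.

The definition of $p_z$ can be rewritten as $Mp_z=\sum_i\sum_{(x,y)\in C_i,\,y-x=z}W_i\circ T_{-x}$. Invariance of $\mathbb{P}$ therefore gives

$$\int\sum_zp_z(\omega)\varphi(z,\omega)\,\mathbb{Q}(d\omega)=\frac1Z\sum_i\int W_i(\omega)\sum_{(x,y)\in C_i}\varphi(y-x,T_x\omega)\,\mathbb{P}(d\omega)\tag{2.1}$$

whenever $\varphi\ge0$ or the left-hand side converges absolutely.

The *chain of environments* $\omega_n:=T_{X_n}\omega$ is a Markov chain with transition operator $Ru:=\sum_zp_z\cdot(u\circ T_z)$. For $\varphi=\nabla u$ with $u$ bounded, the sum over each cycle in (2.1) telescopes, so $\int(Ru-u)\,d\mathbb{Q}=0$. Thus $(\omega_n)$ is stationary under the joint law

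$$\mathbf P:=\mathbb{Q}(d\omega)\,P_{0,\omega}(dX).$$

Since $\mathbb{Q}$ and $\mathbb{P}$ are equivalent, "$\mathbf P$-a.s." means the same as "$P_{0,\omega}$-a.s. for $\mathbb{P}$-a.e. $\omega$".

For a cocycle $F$, set

$$\|F\|^2:=\frac12\int\sum_zp_zF(z)^2\,d\mathbb{Q}=\frac1{2Z}\sum_i\mathbb{E}\Big[W_i\sum_{(x,y)\in C_i}(F(y)-F(x))^2\Big],\tag{2.2}$$

the equality being a case of (2.1). In this notation, $f$ has finite energy if and only if $\|\nabla f\|<\infty$.

**Lemma 2.1.** *There is $\kappa<\infty$ such that $\mathbb{E}|F(e_j)|\le\kappa\|F\|$ for all cocycles $F$ and all $j$.*

**Proof.** By (c), the walk visits $e_j$ by time $N$ with $P_{0,\omega}$-probability at least $\varepsilon_0$. On this event, $|F(e_j,\omega)|\le\sum_{k<N}|F(X_{k+1}-X_k,\omega_k)|$. Integrating with respect to $\mathbf P$ and using stationarity, we get

$$\varepsilon_0\int|F(e_j)|\,d\mathbb{Q}\le N\int\sum_zp_z|F(z)|\,d\mathbb{Q}\le\sqrt2\,N\|F\| .$$

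Finally, $\mathbb{P}\le(Z/c)\,\mathbb{Q}$ by (b). □

It follows that the cocycles with $\|F\|<\infty$ form a Hilbert space $H$. Indeed, by the lemma and the cocycle identity, $F\mapsto F(x)$ is a bounded map into $L^1(\mathbb{P})$ for each $x$. So $\|\cdot\|$ is a norm, and a Cauchy sequence converges in $L^1(\mathbb{P})$, at each $x$, to a cocycle. By Fatou's lemma it also converges in norm.

Let $H_0$ be the closure in $H$ of $\{\nabla u: u\text{ bounded and measurable}\}$. Gradients of bounded functions have mean zero, so Lemma 2.1 gives

$$\mathbb{E}F(e_j)=0\qquad\text{for all }F\in H_0\text{ and all }j.\tag{2.3}$$

For $F,G\in H$, define

$$\mathcal E(F,G):=\frac1Z\sum_i\mathbb{E}\Big[W_i\sum_{(x,y)\in C_i}F(x)\big(G(x)-G(y)\big)\Big].$$

**Lemma 2.2.** *The form $\mathcal E$ is well defined. For $F,G\in H$ and bounded measurable $u$,*

(i) $|\mathcal E(F,G)|\le2\ell\,\|F\|\,\|G\|$,

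(ii) $\mathcal E(F,F)=\|F\|^2$,

(iii) $\mathcal E(\nabla u,G)=-\int u\sum_zp_zG(z)\,d\mathbb{Q}$.

**Proof.** The sums in this proof run over the edges $(x,y)$ of one cycle $C_i$. Since $\sum(G(x)-G(y))=0$, we may change $F(x)$ in the definition of $\mathcal E$ by any term not depending on $x$. Subtracting the value of $F$ at one point of the cycle gives

$$\begin{aligned}\Big|\sum F(x)(G(x)-G(y))\Big|&\le\sum|F(y)-F(x)|\cdot\sum|G(y)-G(x)|\\&\le\ell\,\Big(\sum(F(y)-F(x))^2\Big)^{1/2}\Big(\sum(G(y)-G(x))^2\Big)^{1/2}.\end{aligned}$$

Integrability and (i) now follow from the Cauchy–Schwarz inequality and (2.2). Part (ii) follows from $\sum F(x)^2=\sum F(y)^2$. For (iii), replace $\nabla u(x,\omega)$ by $u(T_x\omega)$ and apply (2.1) to $\varphi(z,\omega)=u(\omega)G(z,\omega)$. □

By (i) and (ii), $\mathcal E$ is bounded and coercive on $H_0$. The Lax–Milgram lemma then says that every bounded linear functional on $H_0$ equals $\mathcal E(\cdot,G)$ for a unique $G\in H_0$. We define the corrector $\chi_j\in H_0$ by

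$$\mathcal E(F,\chi_j)=-\mathcal E(F,\pi_j)\qquad\text{for all }F\in H_0 .$$

Put $\Phi(x,\omega):=x+\chi(x,\omega)$. Taking $F=\nabla u$ for arbitrary bounded $u$ and using (iii), we obtain

$$\sum_zp_z\,\Phi(z)=0\qquad\mathbb{P}\text{-a.s.}\tag{2.4}$$

**Lemma 2.3.** *The chain $(\omega_n)$ is ergodic under $\mathbf P$.*

**Proof.** Let $I$ be a shift-invariant event for the chain, and let $u(\omega):=P_{0,\omega}(I)$. Then $Ru=u$, so $\|\nabla u\|^2=\int u(u-Ru)\,d\mathbb{Q}=0$ by Lemma 2.2. By Lemma 2.1 and (a), $u$ is a.s. constant. Since $u(\omega_n)\to\mathbf 1_I$ a.s. by Lévy's zero–one law, $I$ is trivial. □

## 3. The Lipschitz approximation of the corrector function

Fix $F\in H_0$. Let $B_n:=\{-n,\dots,n\}^d$ and

$$a_n(\omega):=\frac1{(2n+1)^d}\sum_{y\in B_n}|F(y,\omega)|,\qquad n\ge0 .$$

**Lemma 3.1.** *We have $a_n/n\to0$ $\mathbb{P}$-a.s.*

**Proof.** Join $0$ to $y\in B_n$ by adjusting one coordinate after another. The $j$th leg of this path lies in $\{(y_1,\dots,y_{j-1},t,0,\dots,0):|t|\le n\}$. Summing the increments of $F$ along the path and averaging over $y$ gives

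$$a_n(\omega)\le(2n+1)\sum_{j=1}^d\frac1{(2n+1)^j}\sum_{w\in\{-n,\dots,n\}^j\times\{0\}^{d-j}}|F(e_j,T_w\omega)| .$$

We now use the pointwise ergodic theorem (Section 6.2 in [16]). For a measure-preserving action of $\mathbb{Z}^j$, ergodic or not, it states that the averages of an integrable function over centered cubes converge a.s. to a limit with the same expectation. Hence

$$\mathbb{E}\Big[\limsup_{n\to\infty}\frac{a_n}n\Big]\le2\sum_{j=1}^d\mathbb{E}|F(e_j)|\le2d\kappa\|F\| .$$

Replacing $F$ by $F-\nabla u$, with $u$ bounded, changes $a_n$ by at most $2\sup|u|$ and so leaves the left-hand side unchanged. Since $F\in H_0$, the right-hand side can be made arbitrarily small in this way. □

**Proof of Proposition 1.2.** Take $F=\chi_j$ and $\delta:=\varepsilon/(1+2^{d+1})$. By Lemma 3.1,

$$g:=\sup_{n\ge0}\,(a_n-\delta n)$$

is a.s. finite. Let $x\in\mathbb{Z}^d$ and $n:=|x|$. Average the identity $F(x,\omega)=F(y,\omega)-F(y-x,T_x\omega)$ over $y\in B_n$. Since $y-x\in B_{2n}$ and $(4n+1)^d\le2^d(2n+1)^d$, we find

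$$|F(x,\omega)|\le a_n(\omega)+2^da_{2n}(T_x\omega)\le g(\omega)+2^dg(T_x\omega)+\varepsilon|x| .\tag{3.1}$$

Now define

$$f(\omega):=\inf_{y\in\mathbb{Z}^d}\big\{F(y,\omega)+2^dg(T_y\omega)+\varepsilon|y|\big\}.$$

By (3.1) we have $f\ge-g$, and the choice $y=0$ gives $f\le2^dg$. So $f$ is measurable and a.s. finite; we set it to $0$ where it is not finite. The cocycle identity gives

$$F(x,\omega)+f(T_x\omega)=\inf_{y\in\mathbb{Z}^d}\big\{F(y,\omega)+2^dg(T_y\omega)+\varepsilon|y-x|\big\}.$$

The right-hand side is an infimum of $\varepsilon$-Lipschitz functions of $x$, and it equals $f(\omega)$ at $x=0$. Therefore $|F(x)+\nabla f(x)|\le\varepsilon|x|$ for all $x$, as claimed.

As the steps of the walk are bounded, this inequality implies $\|F+\nabla f\|<\infty$. Since $\|F\|<\infty$, the function $f$ has finite energy. □

## 4. The growth bound for functions of finite energy

**Lemma 4.1.** *Let $D_0,D_1\in\mathcal F$, and let $u$ be bounded and measurable with $u=0$ on $D_0$ and $u=1$ on $D_1$. Then for all $n\ge1$,*

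$$\mathbf P(\omega_0\in D_0,\ \omega_k\in D_1\text{ for some }k\le n)\le4\ell^2\,n\,\|\nabla u\|^2 .$$

**Proof.** Let $h(\omega)$ be the $P_{0,\omega}$-probability that $(\omega_k)_{k\ge0}$ reaches $D_1$ without having visited $D_0$. Then $h=0$ on $D_0$, $h=1$ on $D_1$, and $Rh=h$ elsewhere. Put

$$\gamma:=\int_{D_0}Rh\,d\mathbb{Q}.$$

On the event in the lemma, consider the last visit to $D_0$ before the first visit to $D_1$. This is a time $t<n$ such that $\omega_t\in D_0$ and $(\omega_k)_{k>t}$ reaches $D_1$ without having visited $D_0$. For each fixed $t$, the latter event has probability $\gamma$, by stationarity and the Markov property. So the probability in the lemma is at most $n\gamma$.

To bound $\gamma$, let $v$ be any bounded measurable function with $v=0$ on $D_0$ and $v=1$ on $D_1$. By Lemma 2.2(iii) and the invariance of $\mathbb{Q}$,

$$\mathcal E(\nabla v,\nabla h)=-\int v\,(Rh-h)\,d\mathbb{Q}=\int(1-v)(Rh-h)\,d\mathbb{Q}=\gamma .$$

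The choice $v=h$ gives $\gamma=\|\nabla h\|^2$. The choice $v=u$ then gives $\gamma\le2\ell\|\nabla u\|\sqrt\gamma$, by Lemma 2.2(i). Thus $\gamma\le4\ell^2\|\nabla u\|^2$. □

**Proof of Proposition 1.3.** For integers $r\ge0$, let

$$u_r:=\min\{(2^{-r}|f|-1)^+,\,1\}.$$

Then $u_r=0$ on $\{|f|\le2^r\}$ and $u_r=1$ on $\{|f|\ge2^{r+1}\}$. Moreover, $2^r|u_r(\omega')-u_r(\omega)|$ is the length of the part of $[2^r,2^{r+1}]$ lying between $|f(\omega)|$ and $|f(\omega')|$. These lengths sum to at most $|f(\omega')-f(\omega)|$, so their squares sum to at most $|f(\omega')-f(\omega)|^2$. Hence

$$\sum_{r\ge0}4^r\|\nabla u_r\|^2\le\|\nabla f\|^2 .$$

Fix an integer $m\ge1$. By Lemma 4.1,

$$\sum_{r\ge0}\mathbf P\Big(|f(\omega_0)|\le2^r,\ \max_{k\le m4^r}|f(\omega_k)|\ge2^{r+1}\Big)\le4\ell^2m\,\|\nabla f\|^2<\infty .$$

The condition $|f(\omega_0)|\le2^r$ holds for all large $r$. So by the Borel–Cantelli lemma, $\mathbf P$-a.s. we have $\max_{k\le m4^r}|f(\omega_k)|<2^{r+1}$ for all large $r$. For large $n$, choose $r$ with $m4^{r-1}<n\le m4^r$. Then

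$$\max_{k\le n}|f(\omega_k)|<2^{r+1}<4\sqrt{n/m}.$$

Since $m$ is arbitrary, the proposition follows. □

## 5. Proof of the main theorem

The covariance matrix is

$$A:=\int\sum_zp_z(\omega)\,\big(z+\chi(z,\omega)\big)\big(z+\chi(z,\omega)\big)^T\,\mathbb{Q}(d\omega).\tag{5.1}$$

Its entries are finite because the coordinates of $\Phi$ belong to $H$.

**Proof of Theorem 1.1.** *Non-degeneracy.* Let $v\in\mathbb{R}^d$. By (2.3) and Lemma 2.1,

$$|v_j|=\big|\mathbb{E}[v\cdot\Phi(e_j)]\big|\le\kappa\|v\cdot\Phi\|=\kappa\,(v^TAv/2)^{1/2}\qquad\text{for all }j.$$

Hence $A$ is positive definite.

*The martingale.* The process $Y_n:=\Phi(X_n,\omega)$ starts at $0$ and has increments $\xi_k:=Y_{k+1}-Y_k=\Phi(X_{k+1}-X_k,\omega_k)$. For fixed $\omega$, each $Y_n$ takes finitely many values. So by (2.4), for a.e. $\omega$, $(Y_n)$ is a square-integrable $P_{0,\omega}$-martingale with respect to $\mathcal G_n:=\sigma(X_0,\dots,X_n)$.

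By Lemma 2.3 and the ergodic theorem, we have $\mathbf P$-a.s., for every $L\in\mathbb{N}$,

$$\frac1n\sum_{k<n}E_{0,\omega}[\xi_k\xi_k^T\mid\mathcal G_k]\longrightarrow A,\tag{5.2}$$

$$\frac1n\sum_{k<n}E_{0,\omega}\big[|\xi_k|^2\mathbf 1_{\{|\xi_k|>L\}}\mid\mathcal G_k\big]\longrightarrow\int\sum_zp_z|\Phi(z)|^2\mathbf 1_{\{|\Phi(z)|>L\}}\,d\mathbb{Q}.\tag{5.3}$$

The last integral tends to $0$ as $L\to\infty$. This gives the Lindeberg condition: for each $\delta>0$, the left-hand side of (5.3) tends to $0$ when $L$ is replaced by $\delta\sqrt n$.

The martingale invariance principle (see Theorem VIII.3.33 in [12]) states that, under (5.2) and the Lindeberg condition, the polygonal interpolations of $k/n\mapsto Y_k/\sqrt n$ converge in law to a centered Brownian motion with covariance $A$. It applies under $P_{0,\omega}$ for a.e. $\omega$. In particular, the random variables $n^{-1/2}\max_{k\le n}|Y_k|$ are tight under $P_{0,\omega}$.

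*The corrector.* Let $\varepsilon\in\{\frac12,\frac13,\dots\}$, and let $f_1,\dots,f_d$ be the functions given by Proposition 1.2 for $\chi_1,\dots,\chi_d$. Put $\rho_n:=2\max_j\max_{k\le n}|f_j(\omega_k)|$. For $k\le n$,

$$|Y_k-X_k|=|\chi(X_k,\omega)|\le\varepsilon|X_k|+\rho_n\le\varepsilon|Y_k|+\tfrac12|Y_k-X_k|+\rho_n .$$

Consequently,

$$\frac1{\sqrt n}\max_{k\le n}|Y_k-X_k|\le\frac{2\varepsilon}{\sqrt n}\max_{k\le n}|Y_k|+\frac{2\rho_n}{\sqrt n}.$$

By Proposition 1.3, the last term tends to $0$ $P_{0,\omega}$-a.s. There are only countably many values of $\varepsilon$, so all of this holds for $\omega$ outside a single null set.

Let $n\to\infty$ and then $\varepsilon\to0$. By tightness, the left-hand side tends to $0$ in $P_{0,\omega}$-probability. The same then holds for the maximum over $k\le tn$, for any fixed $t\in\mathbb{N}$. Thus $\beta_n$ has the same limit in law as the rescaled martingale. □

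**Proof of Corollary 1.4.** Here $Z=2\sum_i\mathbb{E}W_i<\infty$, and (2.2) reads $\|F\|^2=Z^{-1}\sum_i\mathbb{E}[W_iF(e_i)^2]$. By the Cauchy–Schwarz inequality,

$$\mathbb{E}|F(e_j)|\le\big(Z\,\mathbb{E}W_j^{-1}\big)^{1/2}\|F\| .$$

So Lemma 2.1 holds. Assumptions (b) and (c) were used nowhere else, and the rest of the proof applies unchanged. □

## Appendix A. The resolvent approximation

Formula (5.1) is formula (4.1) of [8], but the corrector is defined there by a limiting procedure. We check that the two definitions agree.

Fix $j$ and let $b:=\sum_zp_zz_j$. For $\lambda>0$, the bounded function $u_\lambda:=\sum_{n\ge0}(1+\lambda)^{-n-1}R^nb$ solves $(\lambda+I-R)u_\lambda=b$. In [8], the $j$th coordinate of the corrector is the cocycle whose value at a unit vector $e$ is the $L^2(\mathbb{P})$-limit of $\nabla u_\lambda(e)$ as $\lambda\to0$. In view of Lemma 2.1, the following lemma identifies it with $\chi_j$.

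**Lemma A.1.** *We have $\|\nabla u_\lambda-\chi_j\|\to0$ as $\lambda\to0$.*

**Proof.** Put $G:=\nabla u_\lambda-\chi_j$. By (2.4), $\sum_zp_zG(z)=Ru_\lambda-u_\lambda+b=\lambda u_\lambda$. For bounded measurable $w$, Lemma 2.2 gives

$$\begin{aligned}\|G\|^2&=\mathcal E(\nabla(u_\lambda-w),G)+\mathcal E(\nabla w-\chi_j,G)\\&\le\lambda\int(w-u_\lambda)u_\lambda\,d\mathbb{Q}+2\ell\,\|\nabla w-\chi_j\|\,\|G\|\\&\le\frac\lambda4\int w^2\,d\mathbb{Q}+2\ell^2\|\nabla w-\chi_j\|^2+\frac12\|G\|^2 .\end{aligned}$$

Hence $\limsup_{\lambda\to0}\|G\|\le2\ell\|\nabla w-\chi_j\|$. This can be made arbitrarily small because $\chi_j\in H_0$. □
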